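\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xcolor}
\usepackage{mdframed}
\usepackage[colorlinks=true,allcolors=blue!60!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\vbl}{\operatorname{vbl}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\anc}{{\downarrow}}

\title{The Distributed Lov\'asz Local Lemma under Its Original Criterion\\ in Nearly Logarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

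\begin{document}
\maketitle

\begin{abstract}
We give a randomized \LOCAL{} algorithm that solves the constructive Lov\'asz Local Lemma on $n$ events in $O(\log n\cdot\log\log n)$ rounds under the criterion $(1+\eps)\,ep(d+1)\le 1$, for every constant $\eps>0$ and every dependency degree $d$. The same bound holds under the asymmetric criterion and under Shearer's optimal criterion, again with slack $1+\eps$. The best previous bound under the symmetric criterion was $O(\log n\cdot\log d)$ [Chung, Pettie, Su; PODC '14], [Ghaffari; SODA '16]. For large $d$, this is the $O(\log^2 n)$ bound of [Moser, Tardos; JACM '10], and all faster general algorithms needed a slack that is polynomial in $d$.

Our algorithm only changes the order in which the Moser--Tardos process resamples events. It weights each violated event by the number of chains of resamplings that the event could start, and it selects events by a few steps of a weighted version of Luby's algorithm. To analyze these steps, we show that in graphs of neighborhood independence $\theta$, $O(\log\theta)$ steps decide half of the total weight in expectation. As a consequence, a maximal independent set of such a graph can be computed with node-averaged complexity $O(\log\theta)$, which is optimal up to a factor $O(\log\log\theta)$.
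\end{abstract}

\section{Introduction and Related Work}
\label{sec:intro}

The Lov\'asz Local Lemma (LLL)~\cite{EL75} is a basic tool of the probabilistic method. Consider $n$ bad events over a set of independent random variables. If each event has probability at most $p$ and shares variables with at most $d$ other events, and if $ep(d+1)\le 1$, then some assignment of the variables avoids all the events. The lemma has an asymmetric form for events of different probabilities, and Shearer~\cite{Shearer85} found the weakest sufficient condition that depends only on the probabilities and on the dependency graph. Moser and Tardos~\cite{MT10} made the lemma constructive. They showed that a solution is found quickly by repeatedly picking a violated event and resampling its variables. Their analysis extends to Shearer's criterion~\cite{KS11}.

In the distributed version of the problem, the events are the nodes of a network, and two events are neighbors if they share a variable. The problem is usually studied in the \LOCAL{} model, where neighbors exchange messages of unbounded size in synchronous rounds. It is a subroutine in many distributed coloring and splitting algorithms, and it is complete for sublogarithmic randomized computation of locally checkable labelings~\cite{CP19}. The known round complexities depend strongly on the criterion that the instance satisfies. In the following discussion, $\eps>0$ is a constant and all algorithms are randomized.

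\paragraph{Distributed Complexity under the Original Criterion.}
The parallel algorithm of Moser and Tardos~\cite{MT10} resamples a maximal independent set (MIS) of violated events in each iteration. If $(1+\eps)\,ep(d+1)\le1$, it stops after $O(\log n)$ iterations, and the same is true under Shearer's criterion with slack $1+\eps$~\cite{KS11,HH17}. With the MIS algorithm of \cite{ABI86,Luby86}, this gives $O(\log^2 n)$ rounds. Chung, Pettie, and Su~\cite{CPS17} showed that in the symmetric case, the MIS can be replaced by a \emph{weak MIS}, an independent set that dominates each node with good probability. They obtained $O(\log n\cdot\log^2 d)$ rounds, and Ghaffari~\cite{Ghaffari16} reduced this to $O(\log n\cdot\log d)$. As pointed out in \cite{HH17}, neither result improves on the algorithm of Moser and Tardos when $d$ is polynomial in $n$.

A better general-purpose subroutine cannot make the cost per iteration negligible. An MIS requires $\Omega(\log n/\log\log n)$ rounds~\cite{KS26}, and even dominating a constant fraction of the nodes by an independent set requires $\Omega\big(\min\big\{\frac{\log d}{\log\log d},\sqrt{\frac{\log n}{\log\log n}}\big\}\big)$ rounds~\cite{BGKO22,KMW16}. On a PRAM, Haeupler and Harris~\cite{HH17} avoid the repeated MIS computations. They enumerate all resampling histories that the random bits allow and compute a single MIS among these histories. A history can however extend over $\Theta(\log n)$ hops, so that a direct \LOCAL{} implementation again takes $\Theta(\log^2 n)$ rounds.

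\paragraph{Distributed Complexity under Polynomial Criteria.}
Much more is known if the criterion is strengthened by a power of $d$. For $(1+\eps)\,epd^2\le 1$, it suffices to resample the violated events whose identifier is locally minimal, which takes $O(\log n)$ rounds~\cite{CPS17}. The algorithm of \cite{CPS17,Ghaffari16} also takes $O(\log n)$ rounds if $ep(d+1)\le d^{-\Omega(1)}$. For criteria $pd^c<1$ with a large constant $c$, a line of work~\cite{FG17,GHK18,RG20,Davies23} recently led to a $\poly(\log\log n)$-round algorithm by Flin, Ghaffari, Halld\'orsson, Maus, and Nolin~\cite{FGHMN26}, who state their result for $c=1000$. These algorithms pay for union bounds over events at distance two or more, which the original criterion does not allow. The best known lower bound is $\Omega(\log\log n)$~\cite{BFH16}. It has thus remained open whether the LLL in its original strength can be solved in nearly logarithmic time, or even in $o(\log^2 n)$ rounds, on all dependency graphs.

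\subsection{Our Contributions}
\label{sec:contributions}

We answer this question positively. We state the result for Shearer's criterion, which is defined in Section~\ref{sec:problem} and which is implied by the symmetric and by the asymmetric criterion.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/2)$, there is a randomized \LOCAL{} algorithm that, with high probability, solves every LLL instance with at most $n$ events that satisfies Shearer's criterion with slack $1+\eps$ in
\[
O\left(\frac{\log n}{\eps}\cdot\log\frac{\log n}{\eps}\right)
\]
rounds. In particular, for constant $\eps$ and arbitrary $d$, instances with $(1+\eps)\,ep(d+1)\le 1$ can be solved in $O(\log n\cdot\log\log n)$ rounds.
\end{theorem}

For example, consider a $k$-uniform hypergraph with $n$ hyperedges in which each hyperedge meets at most $0.99\cdot 2^{k-1}/e-1$ others. Theorem~\ref{thm:main} finds a $2$-coloring without a monochromatic hyperedge in $O(\log n\cdot\log\log n)$ rounds for every $k$. For $k=\Theta(\log n)$, the earlier general algorithms give $O(\log^2 n)$.

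The second factor in Theorem~\ref{thm:main} can often be reduced. We say that a graph has \emph{neighborhood independence} at most $\theta$ if no closed neighborhood contains more than $\theta$ pairwise non-adjacent nodes.

\begin{theorem}\label{thm:bounded}
Assume in addition that the nodes know a bound $\beta\ge2$ on the neighborhood independence of the dependency graph. Then $O\big(\frac{\log n}{\eps}\cdot\log\beta\big)$ rounds suffice.
\end{theorem}

One can always take $\beta=\max\{2,d\}$, so Theorem~\ref{thm:bounded} extends the $O(\log n\cdot \log d)$ bound of \cite{CPS17,Ghaffari16} to Shearer's criterion. If each event depends on at most $k\ge 2$ variables, one can also take $\beta=k$. For constant $k$ and $\eps$, we therefore get $O(\log n)$ rounds, no matter how many events share a variable.

Both theorems rely on a new analysis of Luby's algorithm~\cite{Luby86}, which does not refer to the LLL.

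\begin{theorem}\label{thm:luby}
Let $H$ be a graph with neighborhood independence at most $\theta$, where $\theta\ge2$, and with positive node weights of sum $W$. In $O(\log\theta)$ rounds, a weighted version of Luby's algorithm computes an independent set $I$ such that the nodes that are neither in $I$ nor adjacent to $I$ have expected total weight at most $W/2$.
\end{theorem}

The bound depends neither on the degrees nor on the range of the weights. With unit weights, it bounds the \emph{node-averaged complexity} of MIS, which is the expected time until a node is decided, averaged over all nodes.

\begin{corollary}\label{cor:average}
In graphs with neighborhood independence at most $\theta$, where $\theta\ge 2$, an MIS can be computed with node-averaged complexity $O(\log\theta)$ in the \CONGEST{} model.
\end{corollary}

This generalizes the $O(1)$ bound for line graphs in \cite{BGKO22}. The neighborhood independence is at most the maximum degree, so the lower bound of \cite{BGKO22} shows that $\Omega(\log\theta/\log\log\theta)$ is necessary.

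We do not know whether the factor $\log\log n$ in Theorem~\ref{thm:main} can be removed in general. It also remains open whether a sublogarithmic algorithm exists under the original criterion for all $d$.

\paragraph{Organization of the paper:}
Section~\ref{sec:model} defines the problem and recalls witness DAGs. Section~\ref{sec:overview} explains the ideas and states the algorithms. We prove Theorem~\ref{thm:luby} and Corollary~\ref{cor:average} in Section~\ref{sec:luby}, and Theorems~\ref{thm:main} and~\ref{thm:bounded} in Section~\ref{sec:lll}. Appendix~\ref{sec:tools} proves the standard facts about witness DAGs that we use.

\section{Model and Preliminaries}
\label{sec:model}

\subsection{Mathematical Notation}

For a node $v$ of a graph, $N[v]$ consists of $v$ and its neighbors, and $N[I]:=\bigcup_{v\in I}N[v]$. For node weights $w$ and a node set $S$, we write $w(S):=\sum_{v\in S}w(v)$. We speak of \emph{nodes} in the network and of \emph{vertices} in the directed acyclic graphs (DAGs) of the analysis. The number of vertices of a DAG $D$ is $|D|$. An event holds \emph{with high probability} if it has probability at least $1-n^{-c}$, where $c>0$ is any desired constant.

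\subsection{Problem Definition}
\label{sec:problem}

An LLL instance consists of finitely many independent discrete random variables and of bad events $A_v$ for $v\in V$, where $|V|\le n$ and $n\ge2$. The event $A_v$ is determined by a nonempty set $\vbl(v)$ of variables and has probability $p_v$. In the \emph{dependency graph} $G=(V,E)$, two distinct nodes $u,v$ are adjacent if $\vbl(u)\cap\vbl(v)\neq\emptyset$. A node $v$ is \emph{violated} by an assignment if $A_v$ occurs. The goal is to find an assignment that violates no node.

For a vector $q\in\mathbb{R}_{\ge0}^V$ and an independent set $I$ of $G$, let
\[
Q(I,q):=\sum_{\substack{J\supseteq I\\ J\text{ independent}}}(-1)^{|J\setminus I|}\prod_{v\in J}q_v .
\]
The vector $q$ satisfies \emph{Shearer's criterion} if $Q(\emptyset,q)>0$ and $Q(I,q)\ge0$ for all independent sets $I$. The instance satisfies it \emph{with slack $1+\eps$} if the vector $((1+\eps)p_v)_{v\in V}$ does. A sufficient condition~\cite{KS11} is the asymmetric criterion: there are $z_v\in(0,1)$ with
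\[
(1+\eps)\,p_v\le z_v\prod_{u\in N[v]\setminus\{v\}}(1-z_u)\qquad\text{for all }v\in V.
\]
The symmetric criterion $(1+\eps)\,ep(d+1)\le1$ with $d\ge1$ implies this condition with $z_v=1/(d+1)$.

\subsection{Resampling Tables and Witness DAGs}
\label{sec:dags}

The notions of this subsection are from \cite{MT10,HH17}. A \emph{resampling table} $T$ has an entry $T(x,i)$ for each variable $x$ and each integer $i\ge0$. The entries are independent, and $T(x,i)$ is distributed like $x$. For a sequence $s=(v_1,\dots,v_t)$ of nodes, the \emph{assignment after $s$} gives each variable $x$ the value $T(x,i)$, where $i$ is the number of indices $j$ with $x\in\vbl(v_j)$. The sequence is \emph{legal} if each $v_j$ is violated by the assignment after $(v_1,\dots,v_{j-1})$. Legal sequences are exactly the possible partial runs of the Moser--Tardos process with table $T$.

A \emph{witness DAG} is a finite DAG $D$ whose vertices $a$ have labels $\ell(a)\in V$, such that two distinct vertices $a,b$ are joined by an arc if and only if $\ell(a)\in N[\ell(b)]$. We identify witness DAGs that are isomorphic as labeled graphs, and we set $p(D):=\prod_{a}p_{\ell(a)}$. For $x\in\vbl(\ell(a))$, let $i(a,x)$ be the number of in-neighbors $b$ of $a$ with $x\in\vbl(\ell(b))$. We call $D$ \emph{consistent} (with $T$) if for each vertex $a$, the event $A_{\ell(a)}$ occurs when its variables $x$ have the values $T(x,i(a,x))$.

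For a set $Y$ of vertices, $D\anc Y$ is the subgraph induced by $Y$ and by all vertices that have a directed path to $Y$. We write $D\anc a$ for $D\anc\{a\}$. A sequence $s=(v_1,\dots,v_t)$ defines a witness DAG $D[s]$ on the vertices $1,\dots,t$, where $j$ has label $v_j$ and where $(j,j')$ is an arc if $j<j'$ and $v_j\in N[v_{j'}]$. Every witness DAG has this form, as one sees by listing its labels in a topological order.

\begin{lemma}[\cite{MT10,HH17}]\label{lem:basic}
Let $D$ be a witness DAG and let $s$ be a sequence of nodes.
\begin{enumerate}
\item[(a)] $D$ is consistent with probability exactly $p(D)$.
\item[(b)] If $D$ is consistent, then $D\anc Y$ is a consistent witness DAG whose sinks all lie in $Y$.
\item[(c)] The sequence $s$ is legal if and only if $D[s]$ is consistent.
\end{enumerate}
\end{lemma}

A \emph{history} is a witness DAG with exactly one sink. Let $\calH_v$ be the set of histories whose sink has label $v$. If $s$ is legal and $v$ is violated after $s$, then the \emph{current history} of $v$ is
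\[
h_s(v):=D[s,v]\anc a,
\]
where $D[s,v]$ is the DAG of the sequence $s$ followed by $v$, and $a$ is its last vertex. By Lemma~\ref{lem:basic}, $h_s(v)$ is a consistent history in $\calH_v$.

We use Shearer's criterion only through the following known bound. It is due to Haeupler and Harris~\cite[Section~2.4]{HH17}, who build on \cite{KS11}. (They state it for the sum over any clique of $G$.)

\begin{lemma}[\cite{KS11,HH17}]\label{lem:shearer}
If the instance satisfies Shearer's criterion with slack $1+\eps$, then for all $v\in V$ and all $\rho\in[0,\eps)$,
\[
\sum_{\tau\in\calH_v}(1+\rho)^{|\tau|}\,p(\tau)\le\frac{1+\rho}{\eps-\rho}.
\]
\end{lemma}

\subsection{Communication Model}

We use the \LOCAL{} model on the dependency graph $G$. Each node has a unique identifier and private random bits. In one round, it can compute arbitrarily and send a message of any size to each neighbor. Initially, node $v$ knows $n$, $\eps$, its event $A_v$, and the names and distributions of the variables in $\vbl(v)$. It must output values for $\vbl(v)$ that avoid $A_v$ and that agree with the outputs of its neighbors. The \CONGEST{} model, which appears only in Corollary~\ref{cor:average}, limits identifiers and messages to $O(\log n)$ bits.

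\section{Technical Overview}
\label{sec:overview}

Our algorithm draws a resampling table and then builds a legal sequence in phases. Each phase resamples an independent set of violated nodes. We first explain which independent sets make enough progress, and then why they can be found quickly. For this overview, $\eps$ is a constant.

\subsection{Counting Chains of Resamplings}
\label{sec:overviewweights}

The algorithms of \cite{MT10,CPS17,Ghaffari16} try to dominate every violated node in each phase, because any one of them might start a long chain of further resamplings. Once the table is fixed, however, a node can find out which chains it might start. With high probability, there are only $\poly(n)$ consistent histories and each has at most $L=O(\log n)$ vertices. In $O(L)$ rounds, a node can therefore list all consistent histories in which it appears. Listing the histories in advance is an idea of Haeupler and Harris~\cite{HH17}. We use the list only to define weights, and all later communication is between neighbors.

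Let $\calC$ be the set of consistent histories with at most $L$ vertices. We write $\sigma\prec\tau$ if $\sigma=\tau\anc a$ for a vertex $a$ of $\tau$ other than its sink. Since this implies $|\sigma|<|\tau|$, we can define weights on $\calC$ recursively by
\begin{equation}\label{eq:weight}
w(\sigma):=1+2\sum_{\tau\in\calC:\ \sigma\prec\tau}w(\tau).
\end{equation}
Thus $w(\sigma)$ counts the chains $\sigma\prec\tau_1\prec\dots\prec\tau_k$ in $\calC$, where a chain with $k$ steps is counted $2^k$ times. Path counts have been used in a similar way to guide the local removal of augmenting paths in distributed matching and vertex cover algorithms~\cite{LPP15,FFK21}.

Each violated node takes the weight of its current history, and our potential is the total weight of the violated nodes. Initially it is at most $2^{O(L)}$. When a node $u$ is resampled, the nodes of $N[u]$ that are violated afterwards have histories that extend the history of $u$. By \eqref{eq:weight}, they together weigh at most half as much as $u$ did. Hence, if the resampled set dominates a constant fraction of the weight, the potential drops by a constant factor, and $O(L)$ such phases bring it to zero. No guarantee for individual nodes is needed.

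\subsection{Violated Events Have Small Neighborhood Independence}

In a general graph, dominating a constant fraction of the weight is still slow~\cite{BGKO22}. The graph induced by the violated nodes can have polynomial degree, and under the original criterion even a ball of radius two can contain polynomially many pairwise non-adjacent violated nodes. A single neighborhood is different. If many pairwise non-adjacent neighbors of $v$ are violated, then all of them could be resampled before $v$, and they would all appear in one history with sink $v$. Large histories are unlikely, and we will deduce that the violated nodes induce a graph of neighborhood independence $O(L^2)$ after every legal sequence.

Bounded independence is also central to \cite{FGHMN26}. There, the polynomial criterion provides it for balls of a large constant radius, and it is used to compute ruling sets. We have it only for radius one, and we need domination at distance one.

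\subsection{Luby's Algorithm with Weights}
\label{sec:overviewluby}

Let $H$ be a graph with positive node weights $w$. We run Luby's degree-based algorithm~\cite{Luby86} with weighted degrees. It maintains a set $S$ of active nodes, initially all nodes of $H$, and an independent set $I$, initially empty.

\begin{mdframed}[backgroundcolor=gray!10]
\textbf{Weighted Luby Step}
\begin{enumerate}
\item Each $u\in S$ computes its weighted degree $\deg(u):=w(N[u]\cap S)$. Nodes are ranked by weighted degree, with ties broken by identifiers. A larger degree gives a higher rank.
\item Each $u\in S$ marks itself independently with probability $w(u)/(2\deg(u))$.
\item A marked node joins $I$ if it has no marked neighbor of higher rank.
\item The nodes that joined $I$ and their neighbors are removed from $S$.
\end{enumerate}
\end{mdframed}

The analysis compares two facts. First, in any graph, an average active node loses a constant fraction of its weighted degree in each step. Second, if $H$ has neighborhood independence $\theta$, then only a small part of the total weight can lie on active nodes whose weighted degree has dropped by a factor much larger than $\theta$. After $O(\log\theta)$ steps, the two facts are compatible only if much of the weight is no longer active.

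\subsection{The Resampling Algorithm}
\label{sec:algorithm}

Let $\delta\in(0,1)$ be an error parameter. We define
\begin{equation}\label{eq:parameters}
\lambda:=1+\frac{\eps}{2},\qquad
L:=\left\lceil\log_\lambda\frac{3n}{\eps\delta}\right\rceil,\qquad
\theta:=L(L+3).
\end{equation}

\begin{mdframed}[backgroundcolor=gray!10]
\textbf{Weighted Resampling Algorithm}
\begin{enumerate}
\item Draw the table entries $T(x,0),\dots,T(x,L)$ for each variable $x$. Give $x$ the value $T(x,0)$.
\item Each node $v$ computes $\calC\cap\calH_v$ and the weights \eqref{eq:weight} of these histories.
\item Repeat the following phase $9L$ times.
\begin{enumerate}
\item[(a)] Let $U$ be the set of violated nodes. Each $v\in U$ takes the weight of its current history.
\item[(b)] Compute an independent set $I$ of $G[U]$ by $\lceil 80(1+\ln(80\theta))\rceil$ weighted Luby steps, using fresh random bits.
\item[(c)] Resample the nodes of $I$, that is, advance each of their variables to its next table entry.
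\end{enumerate}
\item Output the current assignment.
\end{enumerate}
\end{mdframed}

If the algorithm ever needs a weight or a table entry that was not prepared in the first two steps, we count the run as a failure.

\section{Technical Details: Luby's Algorithm with Weights}
\label{sec:luby}

In this section, $H$ has neighborhood independence at most $\theta$, neighborhoods are taken in $H$, and the positive node weights $w$ have sum $W$. Let $S_t$ be the set of active nodes after $t$ steps. For every node $u$, let $\deg_t(u):=w(N[u]\cap S_t)$. For $u\in S_t$, we have $\deg_t(u)\ge w(u)>0$, and we define its \emph{relative loss} in the next step as
\[
f_t(u):=1-\frac{\deg_{t+1}(u)}{\deg_t(u)}\in[0,1].
\]
Two adjacent nodes cannot join $I$ in the same step, and the neighbors of a joining node are removed. Hence $I$ is always independent, and the active nodes are exactly the nodes outside $N[I]$.

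The first lemma holds in every graph.

\begin{lemma}\label{lem:step}
For every $t\ge0$, we have $\E\big[\sum_{u\in S_t}w(u)f_t(u)\ \big|\ S_t\big]\ge w(S_t)/20$.
\end{lemma}
\begin{proof}
Fix $S:=S_t$ and write $\deg:=\deg_t$. For $v\in S$, define
\[
y(v):=\sum_{u\in N[v]\cap S}\frac{w(u)}{\deg(u)}.
\]
Let $R:=S\setminus S_{t+1}$ be the set of nodes that the step removes. Then $f_t(u)=w(N[u]\cap R)/\deg(u)$. Exchanging the order of summation gives
\begin{equation}\label{eq:exchange}
\sum_{u\in S}w(u)f_t(u)=\sum_{v\in R}w(v)y(v)
\qquad\text{and}\qquad
w(S)=\sum_{v\in S}w(v)y(v).
\end{equation}
Call $v\in S$ \emph{exposed} if $y(v)\ge1/2$. The other nodes contribute at most $w(S)/2$ to the last sum in \eqref{eq:exchange}, so the exposed nodes contribute at least $w(S)/2$. It therefore suffices to show that each exposed node $v$ is removed with probability at least $1/10$.

The marking probabilities in $N[v]\cap S$ sum to $y(v)/2\ge1/4$. Some node of $N[v]\cap S$ is thus marked with probability at least $1-e^{-1/4}\ge1/5$. For $u\in N[v]\cap S$, let $F_u$ be the event that $u$ is the marked node of highest rank in $N[v]\cap S$. These events are disjoint, and they depend only on the marks in $N[v]$. Given $F_u$, node $u$ joins $I$ unless it has a marked neighbor $z\notin N[v]$ of higher rank. The marks of such nodes $z$ are independent of $F_u$, and each of them has $\deg(z)\ge\deg(u)$. The probability that one of them is marked is therefore at most
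\[
\sum_{z\in N[u]\cap S}\frac{w(z)}{2\deg(u)}=\frac12 .
\]
If $u$ joins $I$, then $v$ is removed. Hence $\Pr(v\in R)\ge\frac12\sum_u\Pr(F_u)\ge1/10$.
\end{proof}

The second lemma is the only place where we use the neighborhood independence. It applies the weighted Caro--Wei argument~\cite{Caro79,Wei81,STY03} to each neighborhood.

\begin{lemma}\label{lem:degrees}
For every node set $S$ of $H$,
\[
\sum_{u\in S}w(u)\cdot\frac{w(N[u])}{w(N[u]\cap S)}\le\theta\cdot W .
\]
\end{lemma}
\begin{proof}
Give each $u\in S$ an independent exponential random variable of rate $w(u)$. Let $J$ be the set of nodes $u\in S$ whose variable is strictly smaller than those of all their neighbors in $S$. Then $J$ is independent, and $\Pr(u\in J)=w(u)/w(N[u]\cap S)$. The sum in the lemma is thus equal to
\[
\E\Big[\sum_{u\in J}w(N[u])\Big]=\E\Big[\sum_{v\in V(H)}w(v)\cdot|N[v]\cap J|\Big]\le\theta\cdot W.\qedhere
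\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:luby}}]
We run $K:=\lceil80(1+\ln(80\theta))\rceil$ steps, each of which takes $O(1)$ rounds. Call $u\in S_t$ \emph{depleted at time $t$} if $\deg_t(u)<\deg_0(u)/(80\theta)$. We bound
\[
X:=\sum_{t=0}^{K-1}\ \sum_{u\in S_t}w(u)f_t(u)
\]
from above by treating the terms of depleted and of non-depleted nodes separately.

By Lemma~\ref{lem:degrees} with $S=S_t$, the nodes that are depleted at time $t$ have total weight at most $W/80$. Since $f_t(u)\le1$, their terms contribute at most $KW/80$ to $X$.

Now fix a node $u$. Both $S_t$ and $\deg_t(u)$ can only shrink over time. The times $t<K$ at which $u$ is active and not depleted therefore form an interval $\{0,\dots,t^*\}$. We have
\[
\exp\Big(-\sum_{t<t^*}f_t(u)\Big)\ \ge\ \prod_{t<t^*}\big(1-f_t(u)\big)\ =\ \frac{\deg_{t^*}(u)}{\deg_0(u)}\ \ge\ \frac1{80\theta}.
\]
Together with $f_{t^*}(u)\le1$, this gives $\sum_{t\le t^*}f_t(u)\le1+\ln(80\theta)\le K/80$. The terms of non-depleted nodes thus also contribute at most $KW/80$, and $X\le KW/40$ holds in every run.

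On the other hand, Lemma~\ref{lem:step} and $S_K\subseteq S_t$ imply $\E[X]\ge K\cdot\E[w(S_K)]/20$. Combining the two bounds gives $\E[w(S_K)]\le W/2$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:average}}]
We use unit weights and repeat the step until no node is active. The result is an MIS. Messages contain only degrees, identifiers, and single bits, and the nodes do not need to know $\theta$. Induced subgraphs of $H$ also have neighborhood independence at most $\theta$, so the preceding proof applies to each block of $K$ steps. This gives $\E|S_{jK}|\le2^{-j}|S_0|$ for all $j\ge0$. The expected number of steps in which a node is active, summed over all nodes, is therefore $\sum_{t\ge0}\E|S_t|\le2K|S_0|$.
\end{proof}

\section{Technical Details: The Resampling Algorithm}
\label{sec:lll}

We now fix an instance that satisfies Shearer's criterion with slack $1+\eps$, and we use the parameters \eqref{eq:parameters}. For the analysis, we view the drawn entries as part of an infinite table. Lemma~\ref{lem:shearer} with $\rho=\eps/2$ and the choice of $L$ give
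\begin{equation}\label{eq:bounds}
\sum_{\tau\in\calH_v}\lambda^{|\tau|}p(\tau)\le\frac3\eps\quad\text{for all }v\in V,
\qquad\qquad
2^L\ge\lambda^L\ge\frac{3n}{\eps\delta}\ge\max\Big\{n,\frac1\delta\Big\}.
\end{equation}

\subsection{Good Tables}

The order of resampling chosen by the algorithm depends on table entries that have not been used yet. We therefore cannot treat these entries as fresh randomness. Instead, we identify properties of the table that make every legal sequence behave well.

\begin{definition}\label{def:good}
A table is \emph{good} if it has the following properties.
\begin{enumerate}
\item[(G1)] Every consistent history has at most $L$ vertices.
\item[(G2)] There are at most $2^L$ consistent histories.
\item[(G3)] If $\calH_v$ contains a consistent history, then every consistent witness DAG whose sinks all have labels in $N[v]$ has at most $\theta$ vertices.
\end{enumerate}
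\end{definition}

The condition on $v$ in (G3) is needed for asymmetric instances. There, an event of tiny probability can have a huge neighborhood with many pairwise non-adjacent violated nodes. We show that such an event is never violated itself.

\begin{lemma}\label{lem:good}
A random table is good with probability at least $1-4\delta$.
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:basic}(a) and \eqref{eq:bounds} throughout. The expected number of consistent histories with more than $L$ vertices is at most $n\cdot\frac3\eps\cdot\lambda^{-L}\le\delta$. Hence (G1) fails with probability at most $\delta$. The expected number of all consistent histories is at most $3n/\eps\le\delta2^L$. By Markov's inequality, (G2) fails with probability at most $\delta$.

For (G3), call a node $v$ \emph{negligible} if $p_v\le\delta/n^{L+1}$. A history in $\calH_v$ with at most $L$ vertices has the form $D[s,v]$ for a sequence $s$ of length less than $L$. There are at most $\sum_{j<L}n^j\le n^L$ such histories, and each is consistent with probability at most $p_v$. Except with probability $\delta$, we thus have $\calC\cap\calH_v=\emptyset$ for all negligible $v$. If (G1) holds as well, then (G3) requires nothing for these nodes.

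Now let $v$ be a node that is not negligible. Let $\mathcal D$ be the set of witness DAGs that have more than $\theta$ vertices and whose sinks all have labels in $N[v]$. For $D\in\mathcal D$, add a vertex with label $v$ that receives an arc from every vertex with a label in $N[v]$. The new vertex is the only sink, so we obtain a history $D^+\in\calH_v$ with $p(D^+)=p_v\cdot p(D)$. The map $D\mapsto D^+$ is injective, because deleting the sink recovers $D$. The probability that some $D\in\mathcal D$ is consistent is therefore at most
\[
\sum_{D\in\mathcal D}p(D)
\ \le\ \frac1{p_v}\sum_{\tau\in\calH_v:\ |\tau|>\theta}p(\tau)
\ \le\ \frac{n^{L+1}}{\delta}\cdot\frac3\eps\cdot\lambda^{-\theta}
\ \le\ \frac\delta n .
\]
The last inequality holds because $\lambda^\theta=(\lambda^L)^{L+1}\cdot\lambda^L\cdot\lambda^L\ge n^{L+1}\cdot\frac1\delta\cdot\frac{3n}{\eps\delta}$. A union bound over $v$ adds at most $\delta$ to the failure probability, for a total of $4\delta$.
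\end{proof}

\begin{lemma}\label{lem:independence}
Assume that the table is good. Let $s$ be a legal sequence and let $U$ be the set of nodes that are violated after $s$. Then $h_s(v)\in\calC$ for all $v\in U$, and $G[U]$ has neighborhood independence at most $\theta$. Moreover, $s$ resamples each variable at most $L$ times.
\end{lemma}
\begin{proof}
For $v\in U$, the history $h_s(v)\in\calH_v$ is consistent, so it lies in $\calC$ by (G1). Let $J\subseteq N[v]\cap U$ be independent, and let $s'$ be $s$ followed by the nodes of $J$ in any order. The nodes of $J$ have pairwise disjoint variable sets, so each of them is still violated when its turn comes. Hence $s'$ is legal. Let $Y$ consist of the last $|J|$ vertices of $D[s']$. By Lemma~\ref{lem:basic}, $D[s']\anc Y$ is consistent and all its sinks have labels in $J\subseteq N[v]$. It has at least $|J|$ vertices, so (G3) gives $|J|\le\theta$.

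For the last claim, suppose that $s$ resamples a variable $x$ exactly $j\ge1$ times, and let $a$ be the last of the corresponding vertices of $D[s]$. The other $j-1$ vertices are in-neighbors of $a$. The consistent history $D[s]\anc a$ thus has at least $j$ vertices, and (G1) gives $j\le L$.
\end{proof}

In particular, if the table is good, the algorithm only needs weights and table entries that it has prepared.

\subsection{The Potential Function}

For a good table and a legal sequence $s$, we define
\[
\Phi(s):=\sum_{v\text{ violated after }s}w(h_s(v)).
\]
All weights are at least $1$, so $\Phi(s)<1$ holds only if the assignment after $s$ solves the instance.

Unfolding \eqref{eq:weight} gives
\begin{equation}\label{eq:chains}
w(\sigma)=\sum_{k\ge0}2^k\cdot\big|\{(\tau_0,\dots,\tau_k)\in\calC^{k+1}:\ \sigma=\tau_0\prec\tau_1\prec\dots\prec\tau_k\}\big| .
\end{equation}
If $a$ is a vertex of $D\anc b$, then every path to $a$ in $D$ lies in $D\anc b$, and hence $(D\anc b)\anc a=D\anc a$. The relation $\prec$ is therefore transitive.

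\begin{lemma}\label{lem:initial}
If the table is good, then $\Phi(s)\le6^L$ for every legal sequence $s$.
\end{lemma}
\begin{proof}
Distinct nodes have distinct current histories, so $\Phi(s)\le\sum_{\sigma\in\calC}w(\sigma)$. We group the chains in \eqref{eq:chains} by their last element $\tau$. There are fewer than $L$ histories $\sigma\prec\tau$. By transitivity, a chain with $k$ steps that ends in $\tau$ consists of $\tau$ and $k$ of these histories, and their order is determined by their sizes. With (G2), we get
\[
\sum_{\sigma\in\calC}w(\sigma)\le\sum_{\tau\in\calC}\sum_{k=0}^L\binom Lk2^k=|\calC|\cdot3^L\le6^L.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:drop}
Assume that the table is good. Let $s$ be legal, let $U$ be the set of nodes that are violated after $s$, and give each $v\in U$ the weight $w(v):=w(h_s(v))$. Let $I\subseteq U$ be independent, and let $s'$ be $s$ followed by the nodes of $I$ in any order. Then $s'$ is legal and
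\[
\Phi(s')\le\frac12\,\Phi(s)+\frac12\,w(U\setminus N[I]).
\]
\end{lemma}
\begin{proof}
The sequence $s'$ is legal because the nodes of $I$ are violated after $s$ and have pairwise disjoint variable sets. Let $U'$ be the set of nodes that are violated after $s'$, and let $v\in U'$. In $D[s',v]$, let $b$ be the last vertex, and let $a_u$ be the vertex of the new resampling of $u\in I$. As $I$ is independent, the only arc that can leave $a_u$ goes to $b$, and it is present if and only if $v\in N[u]$.

First assume that $v\notin N[I]$. The variables of $v$ have not changed, so $v\in U$. No vertex $a_u$ has a path to $b$, so $h_{s'}(v)=h_s(v)$. The nodes of $U'\setminus N[I]$ therefore contribute at most $w(U\setminus N[I])$ to $\Phi(s')$.

Now assume that $v\in N[u]$ for some $u\in I$, where possibly $v=u$. Then $a_u$ is a vertex of $h_{s'}(v)$ other than its sink. All other vertices with a path to $a_u$ come from $s$, and hence $h_{s'}(v)\anc a_u=h_s(u)$. This shows that $h_s(u)\prec h_{s'}(v)$. The histories $h_{s'}(v)$ for $v\in U'\cap N[u]$ are distinct, and they lie in $\calC$ by Lemma~\ref{lem:independence}. By \eqref{eq:weight},
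\[
\sum_{v\in U'\cap N[u]}w(h_{s'}(v))\le\frac12\,w(u).
\]
We sum this over $u\in I$ and use $w(I)\le w(U\cap N[I])=\Phi(s)-w(U\setminus N[I])$ to obtain
\[
\Phi(s')\le w(U\setminus N[I])+\frac12\,w(I)\le\frac12\,\Phi(s)+\frac12\,w(U\setminus N[I]).\qedhere
\]
\end{proof}

\subsection{Distributed Implementation}

\begin{lemma}\label{lem:rounds}
The weighted resampling algorithm can be implemented in $O(L\log\theta)$ rounds of the \LOCAL{} model.
\end{lemma}
\begin{proof}
The nodes that contain a variable $x$ form a clique of $G$. The one with the smallest identifier draws the entries for $x$ and sends them to the others. Step~1 thus takes $O(1)$ rounds.

For Step~2, let $\sigma\in\calC\cap\calH_v$. By transitivity, every history $\tau$ in a chain of \eqref{eq:chains} has a vertex with label $v$. Every vertex of $\tau$ has a path to the sink, and arcs join equal or adjacent labels. The labels of $\tau$ thus form a connected set of at most $L$ nodes of $G$, so they all lie within distance $L$ of $v$. Whether $\tau$ is consistent depends only on the events of these labels and on the entries $T(x,i)$ with $i<L$ of their variables. In $O(L)$ rounds, $v$ collects the events and the table entries of all nodes within distance $L$. It then determines $\calC\cap\calH_v$ and evaluates \eqref{eq:chains} without further communication.

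In Step~3, the nodes must know their current histories. We name each resampling by the pair of its node and its phase. A set of such pairs determines the arcs among them. When $u$ is resampled, it sends the vertex set of its current history, including the new pair, to all nodes of $N[u]$. The in-neighbors of the sink of $h_s(v)$ are the earlier resamplings of nodes in $N[v]$. Apart from the sink, the vertex set of $h_s(v)$ is therefore the union of all sets that $v$ has received. These messages also tell $v$ how often each of its variables has been resampled, so $v$ knows whether it is violated. Steps~3(a) and~3(c) thus take $O(1)$ rounds per phase, and Step~3(b) takes $O(\log\theta)$ rounds. There are $9L$ phases.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
If $\eps<1/n$, each node can learn its entire connected component in $O(n)=O(1/\eps)$ rounds, and one node per component chooses a solution, which exists by \cite{Shearer85}. We may therefore assume that $\eps\ge1/n$. We set $\delta:=n^{-c}/5$, so that $L=O(\eps^{-1}\log n)$ and $\log\theta=O(\log L)$. The round complexity follows from Lemma~\ref{lem:rounds}.

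By Lemma~\ref{lem:good}, the table is good with probability at least $1-4\delta$. Fix a good table. The remaining randomness consists of the marks in the Luby steps. Let $s_j$ be the sequence of the resamplings in the first $j$ phases, which is legal by Lemma~\ref{lem:drop}. Given $s_j$, the graph $G[U]$ of the next phase has neighborhood independence at most $\theta$ by Lemma~\ref{lem:independence}, and its total weight is $\Phi(s_j)$. Step~3(b) runs the number of steps used in the proof of Theorem~\ref{thm:luby}, so $\E[w(U\setminus N[I])\mid s_j]\le\Phi(s_j)/2$. Lemma~\ref{lem:drop} now yields
\[
\E[\Phi(s_{j+1})\mid s_j]\le\frac34\,\Phi(s_j).
\]
Using Markov's inequality, Lemma~\ref{lem:initial}, $(4/3)^9>12$, and \eqref{eq:bounds}, we conclude that
\[
\Pr\big(\Phi(s_{9L})\ge1\big)\le\Big(\frac34\Big)^{9L}\cdot6^L\le2^{-L}\le\delta .
\]
Overall, the output violates no node with probability at least $1-5\delta=1-n^{-c}$.
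\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:bounded}}]
Every induced subgraph $G[U]$ has neighborhood independence at most $\beta$. We can therefore replace $\theta$ by $\beta$ in Step~3(b). A phase then takes $O(\log\beta)$ rounds, and the rest of the proof of Theorem~\ref{thm:main} is unchanged.
\end{proof}

\appendix

\section{Basic Tools}
\label{sec:tools}

For completeness, we prove the facts about witness DAGs from Section~\ref{sec:dags}. The arguments are those of \cite{MT10,HH17}.

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:basic}}]
(a) Fix a variable $x$. The vertices $a$ with $x\in\vbl(\ell(a))$ are pairwise joined by arcs. Since $D$ is acyclic, these arcs order them linearly, so the numbers $i(a,x)$ are distinct. Different vertices therefore impose conditions on disjoint sets of table entries. The condition of vertex $a$ holds with probability $p_{\ell(a)}$, and the claim follows by independence.

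(b) An induced subgraph of a witness DAG is a witness DAG. The graph $D\anc Y$ contains all in-neighbors of each of its vertices. The numbers $i(a,x)$ are thus the same as in $D$, and consistency is preserved. A vertex of $D\anc Y$ outside $Y$ has a path to $Y$. The next vertex on this path also belongs to $D\anc Y$, so the vertex is not a sink.

(c) Let $s=(v_1,\dots,v_t)$ and $x\in\vbl(v_j)$. Every $j'<j$ with $x\in\vbl(v_{j'})$ is an in-neighbor of $j$ in $D[s]$, and all in-neighbors of $j$ are smaller than $j$. Hence $T(x,i(j,x))$ is the value of $x$ after $(v_1,\dots,v_{j-1})$. The consistency condition of vertex $j$ thus says exactly that $v_j$ is violated at that time.
\end{proof}

\end{document}
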